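\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Motivic multiplicativity in $K3^{[2]}$-type]{On motivic multiplicativity of hyper-K\"ahler fourfolds of $K3^{[2]}$-type}
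\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every projective hyper-K\"ahler fourfold of $K3^{[2]}$-type has a multiplicative Chow--K\"unneth decomposition, as conjectured by Shen and Vial. The projectors are explicit polynomials in a cycle lifting the Beauville--Bogomolov class, and this cycle satisfies the Fujiki relation modulo rational equivalence. It follows that the fifth modified diagonal vanishes, as predicted by O'Grady, and that the Chow ring has a multiplicative Fourier decomposition. The proof uses no projective model and applies in every polarization degree.
\end{abstract}

\maketitle

\section{Introduction}

A Chow--K\"unneth (CK) decomposition $\{\pi_i^X\}$ of a smooth projective variety $X$ splits its motive into summands $\h^i(X)$, and grades its Chow groups by
\begin{equation*}
\CH^r_s(X):=(\pi^X_{2r-s})_*\CH^r(X).
\end{equation*}
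It is \emph{multiplicative} (MCK) if the intersection product maps $\h^i(X)\otimes\h^j(X)$ into $\h^{i+j}(X)$. In the language of \cite{Xu26}, a variety with an MCK decomposition has motivic $0$-multiplicativity. If $o_X$ is a zero-cycle of degree one and $\delta_k:X\to X^k$ is the diagonal embedding, the $k$-th modified diagonal is
\begin{equation*}
\Gamma^k(X,o_X):=\bigl((\Delta_X-X\times o_X)^{\otimes k}\bigr)_*(\delta_k)_*[X].
\end{equation*}

Following the work of Beauville and Voisin on K3 surfaces \cite{BV04} and Beauville's splitting conjecture \cite{Bea07}, Shen and Vial \cite{SV16} conjectured that every hyper-K\"ahler variety has an MCK decomposition. O'Grady \cite{OG14} conjectured that $\Gamma^{2n+1}$ vanishes in dimension $2n$. For $K3^{[2]}$-type, Shen and Vial constructed an MCK decomposition of Hilbert squares, and a multiplicative decomposition of the Chow ring of the variety of lines on a very general cubic fourfold. The vanishing of $\Gamma^5$ is known for these two kinds of fourfolds \cite{OG14,Voi15}, and Xu \cite{Xu26} recently proved it for double EPW sextics. These proofs all rely on an explicit model, which is available in only a few polarization degrees. Maulik, Shen and Yin \cite{MSY26} use hyperholomorphic bundles to study the motives of arbitrary varieties of $K3^{[n]}$-type; there the unconditional results concern homological motives.

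Let $X$ be of $K3^{[2]}$-type, with Beauville--Bogomolov form $q$. Let $\mathfrak B\in H^2(X)\otimes H^2(X)$ be the inverse of $q$, and put $\fb:=\delta_2^*\mathfrak B$. Subscripts will indicate pullbacks from factors of a power of $X$, and $p:X^{k+1}\to X^k$ forgets the $0$-th factor. Our main theorem is the following.

\begin{theorem}\label{main}
Let $X$ be a projective hyper-K\"ahler fourfold of $K3^{[2]}$-type. There is a symmetric cycle $L\in\CH^2(X\times X)$ of class $\mathfrak B$ with the following properties, where $l:=\delta_2^*L$.
\begin{enumerate}
\item[(i)] The cycles
\begin{equation}\label{proj}
\pi_0=\frac{l_1^2}{575},\quad \pi_2=\frac{l_1L}{25},\quad \pi_4=\frac{L^2}{2}-\frac{l_1l_2}{50},\quad \pi_6=\frac{l_2L}{25},\quad \pi_8=\frac{l_2^2}{575}
\end{equation}
form a self-dual MCK decomposition of $X$.
\item[(ii)] In $\CH^*(X^k)$ one has
\begin{equation}\label{fujiki}
p_*(L_{01}\cdots L_{0k})=
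\begin{cases}
L_{12}L_{34}+L_{13}L_{24}+L_{14}L_{23}& \text{if } k=4,\\
0& \text{if } k\neq4,
\end{cases}
\end{equation}
and the product gives an isomorphism $\Sym^2\h^2(X)\cong\h^4(X)$.
\item[(iii)] For $o_X:=l^2/575$, one has $\Gamma^k(X,o_X)=0$ if $k\geq5$, and $\Gamma^4(X,o_X)\neq0$.
\end{enumerate}
\end{theorem}

Section 3 contains three consequences.

(1) The cycle $L$ satisfies the quadratic equation of \cite[Conjecture 1]{SV16}, and the Fourier decomposition of $\CH^*(X)$ exists and is multiplicative.

(2) The subring generated by divisors, $l$ and $c_4(X)$ injects into cohomology.

(3) The algebra $\h(X)$ is determined by $\h^2(X)$ with its quadratic form.

\smallskip
The proof has two geometric inputs. The first is a four-point identity for Markman's twisted sheaf \cite{Mar20}, which gives \eqref{fujiki} for $k\le4$. It rests on a theorem of Addington \cite{Add16}. The convolution square of this sheaf was deformed earlier by Markman and Mehrotra \cite{MM15}, and the tensor square that we use appears in \cite{BLT26} for cubic fourfolds. The second input is a Lagrangian correspondence between $X$ and two auxiliary hyper-K\"ahler varieties. It is a Hecke correspondence in the spirit of Voisin's triangle varieties \cite{Voi22}, and its construction uses the lattice triangle argument of \cite{LLPZ24}. Closing chains of these correspondences into loops, we obtain cycles on powers of $X$ which behave like the graph of $-1$ on an abelian variety. They play the role of the elliptic curves in \cite{BV04}, and give \eqref{fujiki} for $k\geq5$.

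\medskip
\textbf{Conventions}. The ground field is $\mathbb C$. Chow groups and motives have rational coefficients, and Tate twists are omitted. If $V$ is a summand of $\h(X)$, a formula containing letters $a,b,\ldots$ in $V$ is an identity between morphisms defined on a tensor power of $V$, with one factor for each letter. Thus $\int abc$ is the morphism $V^{\otimes3}\to\one$ obtained by multiplying and pushing forward to a point. A class on $X$ occurring in a composition of correspondences stands for multiplication by that class.

\section{Proof of Main theorem}

Fix the square $q(h)=2d$ and the divisibility $\varepsilon\in\{1,2\}$ of a primitive polarization $h$. The corresponding moduli space is irreducible \cite{DM19}. Until the last step of the proof, $(X,h)$ is a very general point of a small ball in it, centred at a Hilbert square that will be chosen later. Hence $\CH^1(X)=\Q h$, and the Hodge classes in $H^4(X)=\Sym^2H^2(X)$ are spanned by $h^2$ and $\fb_t:=\fb-h^2/q(h)$.

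We first state the geometric inputs. They are proved after the theorem.

\begin{proposition}\label{prop:kappa}
There is a symmetric cycle $\kappa=\sum\kappa_i\in\CH^*(X\times X)$, with $\kappa_i$ of codimension $i$, such that $[\kappa_2]=-\mathfrak B-\frac1{10}(\fb_1+\fb_2)$ and
\begin{gather}
\kappa_0=2,\qquad\kappa_1=\kappa_3=0,\qquad\kappa_4=\tfrac1{12}\kappa_2^2-\tfrac16\Delta_X,\label{low}\\
p_*\bigl(\kappa_{01}\kappa_{02}\kappa_{03}\kappa_{04}\cdot\operatorname{td}(X)_0\bigr)=\kappa_{12}\kappa_{34}+\kappa_{13}\kappa_{24}+\kappa_{14}\kappa_{23}.\label{four}
\end{gather}
\end{proposition}

\begin{proposition}\label{prop:hecke}
There are integers $n\geq2$ and $e\in\{0,1\}$, and projective hyper-K\"ahler varieties $M_0,M_1$ of dimensions $2n,2n+2e$, with no odd cohomology, of Picard rank one, and with ample classes $h_0,h_1$. They carry cycles $\theta_i\in\CH^2(M_i\times X)$, and there is an effective cycle $Z$ of dimension $2n+2+e$ on $X\times M_0\times M_1$, with the following properties.
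\begin{enumerate}
\item[(a)] At every point $(x,m_0,m_1)$ of $Z$, $\ \theta_{1*}m_1-\theta_{0*}m_0=-\kappa_{2*}x$.
\item[(b)] For suitable symplectic forms $\sigma,\sigma_0,\sigma_1$ on the three factors, $\sigma_1=\sigma_0+\sigma$ on $Z$, and
\begin{equation*}
\mu:=\int_Z(\sigma\bar\sigma)^2(\sigma_0\bar\sigma_0)^{n-1}h_1^e>0.
\end{equation*}
\item[(c)] If $i+j_0+j_1=\dim Z$, $1\le i\le3$, $0\le j_0\le 2n$ and $0\le j_1\le 2n+2e$, then $\int_Zh^ih_0^{j_0}h_1^{j_1}>0$. If $e=1$, then also $\int_Zh^4h_0^{2n-1}>0$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:eff}
If $xh^2+y\fb_t$ is the class of a nonzero effective cycle on $X$, then $x>0$.
\end{lemma}

For reasons of type, $\sigma^3=\sigma_0^{n+1}=\sigma_1^{n+1}h_1^e=0$ in cohomology. Put $\phi:=\sigma^2\sigma_0^{n-1}h_1^e$. Expanding $\sigma_1=\sigma_0+\sigma$ gives, on a resolution of each component of $Z$,
\begin{equation}\label{phi}
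\sigma^2\sigma_1^{n-1}h_1^e=\phi,\qquad
\sigma\sigma_0^nh_1^e=\sigma_0\sigma_1^nh_1^e=-\tfrac n2\phi,\qquad
\sigma\sigma_1^nh_1^e=\tfrac n2\phi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the motive is generated in degree two.}
By \cite{CMP24}, whose existence theorem has no exceptions in dimension four, $X$ contains an irreducible uniruled divisor $D$. Choose a smooth projective threefold $\widetilde D$, a generically finite morphism $i:\widetilde D\to D\subset X$, and a morphism $\rho:\widetilde D\to B$ onto a smooth projective surface with general fibre $\mathbb P^1$. For $\eta\in\CH^1(B)$ put $\Sigma_\eta:=i_*\rho^*\eta$. Fix an ample $\eta$, let $\Sigma$ be the multiple of $\Sigma_\eta$ with $\deg(\Sigma h^2)=1$, and set
\begin{equation*}
o:=\Sigma h^2,\qquad\lambda:=\kappa_{2*}o,\qquad s:=\lambda_1+\lambda_2,\qquad L:=s-\kappa_2 .
\end{equation*}
Then $L$ is symmetric, $[L]=\mathfrak B$ and $L_*o=0$. By \eqref{low}, the cycle $u:=\kappa\exp(-s/2)$ is $2-L+u_4$ modulo codimension $\geq5$, where
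\begin{equation}\label{u4}
u_4=\tfrac1{12}L^2-\tfrac16\Delta_X+\tfrac13Ls-\tfrac16s^2 .
\end{equation}
Identity \eqref{four} holds for $u$ if $\operatorname{td}(X)$ is replaced by $\omega:=\operatorname{td}(X)e^{2\lambda}=1+\omega_2+\omega_4$. Note that $u_*o-2$ has codimension four.

Let $R:=\Delta_X-o\times X$; it kills $[X]$ and fixes cycles of positive codimension. Applying $R$ to the four factors of \eqref{four} and taking codimension $4$ gives \eqref{fujiki} for $k=4$. Restricting the fourth factor to $o$, applying $R$ to the other three and taking codimension $2$ gives \eqref{fujiki} for $k=3$. The cases $k\le2$ are cohomological.

Restricting the last two factors of \eqref{four} to $o$ gives
\begin{equation}\label{two}
u\circ\bigl((u_*o)^2\omega\bigr)\circ u=2u+2\,(u_*o)\times(u_*o).
\end{equation}
Apply $R\otimes R$ and take codimension $2$. The case $k=3$ gives $L\circ L^2=0$, so \eqref{u4} yields
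\begin{equation*}
-8\bigl(-\tfrac16L+\tfrac13L\circ\lambda\circ L\bigr)+4L\circ\omega_2\circ L=-2L .
\end{equation*}
That is, $L\circ\xi\circ L=L$ for $\xi:=\frac45\lambda-\frac65\omega_2$. Thus $L\circ\xi$ is a projector lifting the K\"unneth projector onto $H^2(X)$. Let $V$ be its image. The form $q(a,b):=\int\xi ab$ on $V$ is nondegenerate with inverse $L$, and $V$ has dimension $23$. To \emph{contract} two letters means to substitute $L$ for them. What we have proved reads
\begin{equation}\label{F4}
\begin{gathered}
\textstyle\int1=\int a=\int ab=\int abc=0,\\
\textstyle\int abcd=q(a,b)q(c,d)+q(a,c)q(b,d)+q(a,d)q(b,c).
\end{gathered}
\end{equation}
Write $V=\Q h\oplus\ft$ orthogonally. Then $\ft$ has dimension $22$, and $\CH^j(\ft)=0$ for $j\le1$. Put $l_t:=l-h^2/q(h)$. We write $t^k$ for a product of $k$ letters in $\ft$.

Let $l'$ be $l$ or $l_t$. We claim that
\begin{equation}\label{basis}
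(1,\ a,\ ab,\ l'a,\ l'^2):\ \one\oplus V\oplus\Sym^2V\oplus V\oplus\one\longrightarrow\h(X)
\end{equation}
is an isomorphism. By \eqref{F4}, the Gram matrix of the intersection pairing is block anti-triangular, and its anti-diagonal blocks are invertible. Indeed, $\int l\,ab=25q(a,b)$ and $\int l^2=575$. The form $\int l_tab$ is $24q$ on $\ft$ and $22q$ on $\Q h$, and $\int l_t^2=528$. The middle block is $2\id+q\otimes q$, with inverse $\frac12(\id-\frac1{25}q\otimes q)$.

So \eqref{basis} is the inclusion of an orthogonal summand. Let $\pi_N$ be the self-adjoint projector onto its complement. It is homologically trivial, and it kills $1$, $a$ and $ab$. Applying $\pi_N\otimes\pi_N$ to \eqref{two} and taking codimension $4$ gives
\begin{equation*}
4\,\pi_N\circ u_4\circ u_4\circ\pi_N=2\,\pi_N\circ u_4\circ\pi_N .
\end{equation*}
Put $\lambda_N:=\pi_{N*}\lambda$. By \eqref{u4}, the two sides are $\frac19\pi_N$ and $-\frac13\pi_N$ modulo $\Q\,\lambda_N\times\lambda_N$. Hence $\pi_N$ is a multiple of $\lambda_N\times\lambda_N$. Since $\lambda_N$ is homologically trivial, $\pi_N=\pi_N\circ\pi_N=0$. This proves the claim.

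In particular, a morphism to $\h(X)$ vanishes if it pairs to zero with the five entries of \eqref{basis}. Also $\CH^2(X)=\CH^2(\ft)\oplus\CH^2(\Sym^2V)$. The second component of a class $\gamma$ is determined by $\int\gamma ab$. If that component vanishes, then $\int\gamma\, l_tt=24q(\gamma,t)$.

\medskip
\emph{Step 2: the class $\Sigma$ is annihilated by $\ft$.}
We use the following form of the Bloch--Srinivas principle \cite{BS83}.

\smallskip
$(*)$ \emph{Let $Y$ be smooth and projective. A morphism $\ft\to\h(Y)$ given by a cycle in $\CH^2(Y\times X)$ is zero if it vanishes at the general point of $Y$.}

\smallskip\noindent
Indeed, the cycle is then supported over a divisor of $Y$. As $H^1(X)=0$, it is a sum of cycles $\gamma\times X$ and $\gamma'\times h$, which the projector onto $\ft$ kills.

Points of a fibre of $\rho$ are rationally equivalent. So $(*)$ gives $i^*t=\rho^*t_B$, where $t_B:=d_0^{-1}\rho_*i^*(ht)$ and $d_0$ is the degree of $h$ on a fibre. Since $i_*[\widetilde D]$ is a positive multiple of $h$, we obtain, for all $k\geq0$,
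\begin{equation}\label{ruled}
\int h\,t^k=0,\qquad\int\Sigma_\eta\,t^k=0,\qquad\int\Sigma_\eta\, h\,t^k=d_0\int_B\eta\,t_B^k .
\end{equation}
Moreover $\int\Sigma_\eta ht\in\CH^1(\ft)=0$. Comparing the pairings with $ab$ and $l_tt$, we find
\begin{equation}\label{Sigma}
\Sigma=\frac1{50q(h)}\Bigl(\frac{24}{q(h)}h^2-l_t\Bigr)+\gamma,\qquad \Sigma_\eta=\deg(\eta\eta_0)\,\Sigma,
\end{equation}
where $\gamma\in\CH^2(\ft)$ and $\eta_0:=\rho_*i^*h^2$. The divisor $\eta_0$ is not numerically trivial.

We show that $J:=\int\Sigma h\,t^2$ vanishes. By \eqref{ruled} and \eqref{Sigma}, every one-cycle $C$ on $\widetilde D$ satisfies
\begin{equation}\label{curves}
\int i_*C\cdot t^2=d_0^{-1}\deg(C\cdot\rho^*\eta_0)\,J .
\end{equation}
Let $Y$ be a smooth projective scheme surjecting onto $\widetilde D\times_D\widetilde D$, with projections $p_1,p_2$. The sequence
\begin{equation*}
H^2(D)\longrightarrow H^2(\widetilde D)\xrightarrow{\ p_1^*-p_2^*\ }H^2(Y)
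\end{equation*}
is exact by \cite[\S8.2]{Del74}, and $H^2(D)=H^2(X)$ because $X\setminus D$ is affine. If $\rho^*\eta_0$ were in the kernel of $p_1^*-p_2^*$, it would be the pullback of a Hodge class on $X$, hence a multiple of $i^*h$. This is impossible, since it is nonzero and has degree zero on the fibres of $\rho$. So there is a curve $C'\subset Y$ such that $C:=p_{1*}C'-p_{2*}C'$ has $\deg(C\cdot\rho^*\eta_0)\neq0$. As $i_*C=0$, \eqref{curves} gives $J=0$.

Now pair $t\Sigma$ with the entries of \eqref{basis} for $l'=l_t$. The pairings with $1$, $t$, $t^2$, $l_tt$ and $l_t^2$ vanish by \eqref{ruled}. The pairing with $h$ lies in $\CH^1(\ft)=0$, and the pairing with $l_th$ vanishes for dimension reasons. The pairing with $ht$ is $J$, and the pairing with $h^2$ vanishes because $L_*o=0$. Therefore
\begin{equation}\label{tSigma}
t\cdot\Sigma=0 .
\end{equation}

By \eqref{Sigma}, the intersection number of $\Sigma$ with $xh^2+y\fb_t$ is $x$. Lemma \ref{lem:eff} then shows that the inequalities of Proposition \ref{prop:hecke}(c) with $i=2$ remain true when $h^2$ is replaced by $\Sigma$.

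\medskip
\emph{Step 3: closed chains of correspondences.}
Let $t_0:\ft\to\h(M_0)$ and $t_1:\ft\to\h(M_1)$ be the $\ft$-components of $\theta_0$ and $\theta_1+M_1\times\lambda$. Proposition \ref{prop:hecke}(a) and $(*)$, applied to resolutions of the components of $Z$, give
\begin{equation}\label{ward}
(t_1-t_0-t)\cdot Z=0 .
\end{equation}
For $a\in H^*(X,\mathbb C)$, let $Z_a:H^*(M_0)\to H^*(M_1)$ be the correspondence obtained by pushing forward $a\cdot[Z]$, and let $Z'_a$ be its transpose.

For $r\geq1$, consider $X^{2r}\times M_0^r\times M_1^r$ with coordinates $x_j,y_j,m_j,m'_j$, where $j\in\mathbb Z/r$. Define $W_r\in\CH_{4r}(X^{2r})$ as the pushforward of the intersection product
\begin{equation*}
\prod_jZ(x_j,m_j,m_j')\cdot Z(y_j,m_{j+1},m_j').
\end{equation*}
When \eqref{ward} is summed around the loop, the terms $t_0$ and $t_1$ cancel. Hence
\begin{equation}\label{loop}
\Bigl(\sum_jt(x_j)-\sum_jt(y_j)\Bigr)\cdot W_r=0 .
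\end{equation}
The Lefschetz trace formula gives
\begin{equation}\label{trace}
\int_{W_r}\prod_ja_j(x_j)\,b_j(y_j)=\operatorname{Tr}\bigl(Z'_{b_r}Z_{a_r}\cdots Z'_{b_1}Z_{a_1}\bigr).
\end{equation}
By \eqref{tSigma}, if we multiply $W_r$ by $\Sigma(y_j)$ and push forward along $y_j$, then \eqref{loop} persists with the term $t(y_j)$ omitted. We call this \emph{closing} the factor $y_j$.

Let $\mathcal P_j$ be the space of symmetric morphisms $\ft^{\otimes j}\to\one$, with arbitrary Tate twists. The symmetrized tensor product makes $\mathcal P:=\prod_j\mathcal P_j$ a commutative ring. The form $q\in\mathcal P_2$ is not a zero divisor. Indeed, contraction defines a Laplacian $\partial$ with $\partial(qP)=q\,\partial P+(44+4j)P$ for $P\in\mathcal P_j$. If $\partial^kP\neq0=\partial^{k+1}P$, then $\partial^{k+1}(qP)$ is a positive multiple of $\partial^kP$. Put
\begin{equation*}
f:=\int_X\exp(t),\qquad f_B:=\int_B\exp(t_B),
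\end{equation*}
and let $f^-$ and $f_B^-$ be obtained by changing $t$ to $-t$. By \eqref{F4}, the lowest term of $f$ is $q^2/8$. The series $f_B$ is a positive multiple of $\int h^2\exp(t)$, so its lowest term is a positive multiple of $q$.

\medskip
\emph{Step 4: the series $f$ is even.}
Put $\Phi_a:=Z'_\Sigma Z_a$. The class $\Phi_{\sigma^2}(\bar\sigma_0)$ has type $(2,0)$, and we show that it is nonzero. The class $Z_\Sigma(1)$ is algebraic of codimension $e$. It equals $c\,h_1^e$ with $c>0$, by the end of Step 2. Since $\sigma\Sigma=\bar\sigma\Sigma=0$ by \eqref{tSigma}, Proposition \ref{prop:hecke}(b) gives
\begin{equation*}
Z_\Sigma(\sigma_0^{n-1}\bar\sigma_0^n)=c\,\sigma_1^{n-1}\bar\sigma_1^nh_1^e .
\end{equation*}
Using \eqref{phi} and its conjugate, we get
\begin{equation*}
\int_{M_0}\Phi_{\sigma^2}(\bar\sigma_0)\,\sigma_0^{n-1}\bar\sigma_0^n
=c\int_Z\sigma^2\bar\sigma_0\,\sigma_1^{n-1}\bar\sigma_1^nh_1^e=-\frac n2\,c\mu\neq0 .
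\end{equation*}
By conjugation, $\Phi_{\bar\sigma^2}(\sigma_0)$ is a nonzero multiple of $\bar\sigma_0$. So $\Phi_{\bar\sigma^2}\Phi_{\sigma^2}$ has a nonzero eigenvalue, and its $k$-th power has nonzero trace for some $k\geq1$.

Close all the factors $y_j$ of $W_{2k}$. We obtain $W\in\CH_{4k}(X^{2k})$ with
\begin{equation*}
\sum_jt(x_j)\cdot W=0,\qquad
\int_W\prod_{j\text{ odd}}\sigma(x_j)^2\prod_{j\text{ even}}\bar\sigma(x_j)^2\neq0 .
\end{equation*}
The first relation gives $\sum_{\rm odd}\sigma(x_j)=-\sum_{\rm even}\sigma(x_j)$ on $[W]$. Raising it to the power $2k$, we may replace $\prod_{\rm odd}\sigma(x_j)^2$ by $\prod_{\rm even}\sigma(x_j)^2$ in the integral. Hence $W$ has nonzero degree over the product of the even factors.

Now integrate $\exp(\sum_{\rm odd}t)=\exp(-\sum_{\rm even}t)$ over $W$. The pushforward of $W$ to either copy of $X^k$ is a multiple of the fundamental class. So $c_1f^k=c_2(f^-)^k$ for rational numbers $c_1$ and $c_2\neq0$. Comparing lowest terms gives $c_1=c_2$. The series $\sum_{j<k}f^j(f^-)^{k-1-j}$ is not a zero divisor, since its lowest term is a nonzero multiple of a power of $q$. Therefore $f=f^-$, that is,
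\begin{equation}\label{odd}
\int t^j=0\qquad\text{for all odd } j .
\end{equation}

\medskip
\emph{Step 5: the cubic form of $B$ vanishes.}
Consider the following composition, according to the value of $e$:
\begin{align*}
e=0:&\quad \Q\xrightarrow{Z_{h^3}}\Q h_1\xrightarrow{Z'_\Sigma}\Q h_0\xrightarrow{Z_h}\Q\xrightarrow{Z'_\Sigma}\Q,\\
e=1:&\quad \Q\xrightarrow{Z_{h}}\Q\xrightarrow{Z'_{h^4}}\Q h_0\xrightarrow{Z_h}\Q h_1\xrightarrow{Z'_\Sigma}\Q .
\end{align*}
The terms are the algebraic classes of codimension $0$ or $1$, alternately on $M_0$ and $M_1$. Every arrow is nonzero, by Proposition \ref{prop:hecke}(c) and the end of Step 2. So the composition has a nonzero eigenvalue on $H^*(M_0)$, and its $k$-th power has nonzero trace for some $k$.

In $W_{2k}$, close the factors $y_j$ for which $b_j=\Sigma$ in \eqref{trace}. Then apply $\rho_*i^*$ to every factor $x_j$, and call the result $W'$. Relation \eqref{loop} persists, with $t_B$ on the factors $B$. The images in $X$ of $\widetilde D$ and of a fibre of $\rho$ are homologous to positive multiples of $h$ and $h^3$. So the nonzero trace computes one of the degrees of $W'$, up to a positive factor.

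If $e=0$, then $W'\in\CH_{2k}(B^{2k})$ is killed by $\sum t_B(x_j)$ and has nonzero degree over one half of the factors. As in Step 4, this gives $f_B=f_B^-$.

If $e=1$, then $W'\in\CH_{4k}(B^{2k}\times X^k)$ is killed by $\sum t_B-\sum t$ and has nonzero degree over $X^k$. Hence $f^k=c'f_B^{2k}$ for some $c'\in\Q$, and $c'\neq0$ by the lowest terms. By \eqref{odd}, the term of degree $4k+1$ shows that $q^{2k-1}\int_Bt_B^3=0$.

In both cases we conclude that
\begin{equation}\label{cubic}
\int h^2t^3=0 .
\end{equation}

\medskip
\emph{Step 6: the Fujiki relation for $k\geq5$.}
By \eqref{odd}, $\int l_tt^3=0$. Together with \eqref{ruled}, \eqref{Sigma} and \eqref{cubic}, this gives $\int\gamma t^3=0$. By \eqref{F4}, this says $q\cdot\gamma=0$ in $\mathcal P$, so $\gamma=0$. Now \eqref{tSigma} becomes
\begin{equation*}
24\,h^2t=q(h)\,l_tt .
\end{equation*}
Thus, for $j\geq1$, the integral $\int h^it^j$ is a multiple of a contraction of $\int t^{i+j}$ or of $\int h\,t^{i+j-1}$. By \eqref{ruled} and \eqref{odd}, the integral of any odd number of letters in $V$ vanishes.

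Put
\begin{equation*}
\begin{gathered}
S(a,b,c):=q(a,b)c+q(b,c)a+q(c,a)b,\\ P(a,b,c):=abc-\tfrac1{25}\,l\,S(a,b,c).
\end{gathered}
\end{equation*}
We show that $P=0$. It pairs to zero with $1$, $V$ and $\Sym^2V$. By the shape of the Gram matrix, it therefore lies in the summand $\one\oplus V$ of \eqref{basis} spanned by $1$ and $a$. This summand is isotropic, so
\begin{equation*}
\int P(a,b,c)P(a',b',c')=0 .
\end{equation*}
Let $\nu(a,b,c,d):=\int l\,abcd$ and $\nu'_{ab}:=\int l^2ab$. The contraction of $\nu'$ is $\int l^3=0$. Contracting $a$ with $a'$ in the last display gives
\begin{multline*}
525\,\nu(b,c,b',c')=23\bigl(q_{bc}\nu'_{b'c'}+q_{b'c'}\nu'_{bc}\bigr)\\
-\bigl(q_{bb'}\nu'_{cc'}+q_{bc'}\nu'_{cb'}+q_{cb'}\nu'_{bc'}+q_{cc'}\nu'_{bb'}\bigr).
\end{multline*}
Contracting $b$ with $b'$ gives $525\nu'=21\nu'$. Hence $\nu'=0$ and $\nu=0$. So $P$ pairs to zero with $lV$. It pairs to zero with $l^2$ because $7$ is odd. Therefore
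\begin{equation}\label{abc}
abc=\tfrac1{25}\,l\,\bigl(q(a,b)c+q(b,c)a+q(c,a)b\bigr).
\end{equation}
Multiplying by a further letter and contracting it with $a$ gives $23\,l\,bc=q(b,c)l^2$. Doing the same with $b$ gives $23\,l^2c=l^2c$, so $l^2c=0$. Hence any product of five letters vanishes, and \eqref{fujiki} holds for all $k$.

The Gram matrix of \eqref{basis} for $l'=l$ is now anti-diagonal. Inverting its blocks gives
\begin{equation}\label{sum}
\Delta_X=\pi_0+\pi_2+\pi_4+\pi_6+\pi_8 ,
\end{equation}
with the cycles \eqref{proj}.

\medskip
\emph{Step 7: specialization and conclusion.}
Identities \eqref{fujiki} and \eqref{sum}, the symmetry of $L$ and its cohomology class are all preserved by specialization of cycles. We have proved them at a very general point of an irreducible moduli space. Spreading out $L$ and specializing, we obtain them on every member of that space. As $d$ and $\varepsilon$ were arbitrary, they hold on every projective fourfold of $K3^{[2]}$-type.

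For any such fourfold, \eqref{fujiki} shows that the $\pi_i$ are orthogonal projectors. They lift the K\"unneth projectors, and their images are the five summands of \eqref{basis} with $l'=l$. Thus $\h^{2j}(X)$ consists of products of $j$ letters, and $\h^4(X)\cong\Sym^2\h^2(X)$. By \eqref{fujiki}, the integral over $X$ of a product of summands vanishes unless their degrees add up to $8$. For three summands this is multiplicativity, by self-duality. This proves (i) and (ii).

Finally, $X\times o_X=\pi_8$. So the components of $\Gamma^k(X,o_X)$ are the integrals of products of $k$ summands of degree at least $2$. They vanish for $k\geq5$. For $k=4$, the Fujiki form is a nonzero component. This proves (iii).
\end{proof}

\begin{remark}
The cycle $o_X$ has degree one, but we do not show that it is the class of a single point, as it is in the original formulation of \cite{OG14}. Nor do we show that the cohomological equality $c_2(X)=\frac65\fb$ lifts to $c_2(X)=\frac65l$. The proof is specific to dimension four.
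\end{remark}

It remains to prove Lemma \ref{lem:eff} and the two propositions. We start by choosing the special fibre. Let $S$ be a K3 surface with $\operatorname{Pic}(S)=\mathbb ZH$ and $H^2=2g$, where
\begin{equation*}
\varepsilon^2g=d+k^2,\qquad k\gg0,\qquad k\text{ odd if }\varepsilon=2 .
\end{equation*}
Let $X_0:=S^{[2]}$, let $2\delta$ be the class of its exceptional divisor, and put $h:=\varepsilon H-k\delta$. This class has square $2d$ and divisibility $\varepsilon$. It is also ample. Indeed, by \cite[\S13]{BM14b}, a wall between $H$ and $h$ would give positive integers $x,y$ with $y^2-gx^2\in\{1,5\}$ and $x^2d<20$. Then $(\varepsilon y-kx)(\varepsilon y+kx)$ would be positive and bounded independently of $k$, which is impossible for large $k$.

Let $\mathcal X\to T$ be a locally complete polarized family over a smooth base, with special fibre $X_0$. We freely replace $T$ by an \'etale neighbourhood of $0$ or by a small ball.

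\begin{proof}[Proof of Lemma \ref{lem:eff}]
We use a specialization argument of the kind found in \cite{Ott15}. The cycle specializes to an effective cycle of class $xh^2+y\fb_t$ on $X_0$, where $H$ is nef. So its intersection with $H^2$ is nonnegative, and its intersection with $h^2$ is positive. The numbers $h^4$, $h^2H^2$ and $\fb_th^2$ are positive, whereas
\begin{equation*}
\fb_tH^2=48g-4\varepsilon^2g^2/d<0 .
\end{equation*}
If $x\le0$, then positivity against $h^2$ forces $y>0$, and the intersection with $H^2$ is negative.
\end{proof}

We next describe $X_0$ as a moduli space of stable objects. Put $v:=(1,0,-1)$, and identify $H^2(X_0)$ with $v^\perp$ in the Mukai lattice. Let $\Lambda$ be the saturation of $\mathbb Zv+\mathbb Zh$. It is positive definite, and its isometry class does not depend on $k$. Choose a basis $v,w$ of $\Lambda$ with $(v,w)=e-1$ for some $e\in\{0,1\}$, and put $n:=w^2/2+1$.

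Write $y_\Lambda$ for the orthogonal projection of $y$ to $\Lambda_{\mathbb R}$. The algebraic Mukai lattice has discriminant $2g$. So an algebraic class $y\notin\Lambda$ satisfies $y^2\le y_\Lambda^2-2g/\operatorname{disc}\Lambda$. For large $k$ this implies:
\begin{equation}\label{small}
\text{if } y^2\geq-2\text{ and } |y_\Lambda|\le2|v|+2|w|,\text{ then }y\in\Lambda .
\end{equation}
In particular, no $(-2)$-class is orthogonal to $\Lambda$. Hence $y\mapsto y_\Lambda\in\Lambda_{\mathbb R}\cong\mathbb C$ is the central charge of a Bridgeland stability condition $\mathfrak s$.

Since $h$ is ample, we may take $\mathfrak s$ at the end of a path that starts in the Gieseker chamber of $v$, and along which the Bayer--Macr\`i class stays ample on $X_0$. Such a path meets only fake walls, and crossing a fake wall changes the universal object by an autoequivalence \cite[Theorems 1.1 and 5.7, \S\S6 and 8]{BM14b}. So $X_0=M_{\mathfrak s}(v)$, and the universal object $\cE$ is the image of the universal ideal sheaf under an autoequivalence of $D^b(S)$.

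Let $\Psi(A)$ be the complex on $X_0$ with fibres $\RHom(\cE_x,A)$. We twist $\cE$ by a square root of a line bundle on $X_0$ so that $c_1(\Psi\cE_x)=0$. Thus our complexes live on a $\mu_2$-gerbe, which we extend over $\mathcal X$ and omit from the notation. Their Chern characters lie in the usual rational Chow groups. Addington \cite[\S3]{Add16} proved that $\Psi$ is spherical, and that its right adjoint satisfies
\begin{equation}\label{add}
\Psi^R\Psi\cong\id\oplus\id[-2].
\end{equation}

We use the semiregularity theorem in the following form, which also holds on gerbes \cite{BF03,Pri24}; see also \cite{Per26}.

\smallskip
(SR) \emph{Let $G$ be a simple perfect complex without negative self-extensions on the special fibre $Y$ of a smooth projective family over $T$. Suppose that $\ch_1(G)$ and $\ch_2(G)$ remain Hodge classes over $T$, and that the semiregularity map $\Ext^2(G,G)\to H^2(\cO_Y)\oplus H^3(\Omega^1_Y)$ is injective. Then the relative moduli space of complexes \cite{Lie06} is smooth over $T$ at $G$.}

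\smallskip\noindent
Up to signs, the image of this map contains $(\zeta\ch_0,\zeta\ch_1)$ for $\zeta\in H^2(\cO_Y)$, and $(\zeta\lrcorner\ch_1,\zeta\lrcorner\ch_2)$ for $\zeta\in H^1(T_Y)$ \cite[\S4]{BF03}.

\begin{proof}[Proof of Proposition \ref{prop:kappa}]
\emph{Step 1: Markman's complex.}
Let $\cK$ be the complex on $X_0\times X_0$ with fibres $\RHom(\cE_x,\cE_y)$. Its cohomology sheaves are $\cO_\Delta$ in degree $2$ and a reflexive sheaf $F$ of rank two in degree $1$, locally free off the diagonal \cite{Mar20}. Serre duality gives ${}^t\cK\cong\cK^\vee[-2]$. Near a point of the diagonal,
\begin{equation}\label{local}
\cK\cong[\,\cO\xrightarrow{d_0}\cO^4\xrightarrow{d_1}\cO\,],
\end{equation}
where the entries of each differential generate the ideal of the diagonal. Since $d_0$ is a syzygy of the regular sequence $d_1$, it is the contraction of $d_1$ with a nondegenerate alternating form. The Koszul complex then gives a resolution
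\begin{equation}\label{res}
0\longrightarrow\cO\longrightarrow\cO^4\longrightarrow\cO^5\longrightarrow F\longrightarrow0 ,
\end{equation}
in which the entries of the first map generate the ideal of the diagonal.

Dualizing the triangle $F[-1]\to\cK\to\cO_\Delta[-2]$ shows that ${}^t\cK\cong(\tau_{\le1}F^\vee)[-1]$. Since $F$ has rank two and trivial determinant, ${}^tF\cong F^*\cong F$. Hence ${}^t\cK\cong\cK$.

Put $\kappa:=-\ch(\cK)$. Its $H^2\otimes H^2$ component is $-\mathfrak B$, by Mukai's isometry. Moreover $\kappa_2|_\Delta=-c_2(X_0)=-\frac65\fb$. This gives the stated value of $[\kappa_2]$. By \cite{Mar02}, $c_4(-\cK)=[\Delta]$. Finally, \eqref{add} and adjunction give
\begin{equation}\label{even}
\begin{gathered}
\cK\circ\cK\cong\cK[-2]\oplus\cK[-4],\\
\Ext^*(\cK,\cK)\cong HH^*(S)\otimes H^*(\mathbb P^1\times\mathbb P^1).
\end{gathered}
\end{equation}
In particular, $\cK$ is simple and has no odd self-extensions.

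\medskip
\emph{Step 2: the four-point identity on $X_0$.}
We claim that
\begin{equation}\label{G}
G:=Rp_*(\cK_{01}\cK_{02}\cK_{03}\cK_{04})[4]\cong\cK_{12}\cK_{34}\oplus\cK_{13}\cK_{24}\oplus\cK_{14}\cK_{23},
\end{equation}
where the products are derived tensor products.

Let $\Theta:D^b(X_0)\to D^b_{\mathfrak S_2}(S\times S)$ be the functor with kernel $\cE\boxtimes\cE$. Both categories have Serre functor $[4]$, so the two adjoints of $\Theta$ coincide; call them $\Theta'$. The kernel of $\Theta'\Theta$ is $(\Sym^2\cK)[4]$.

Off the diagonal, $\Sym^2\cK$ is $(\bigwedge^2F)[-2]=\cO[-2]$. Near the diagonal it is represented by
\begin{equation*}
\cO\to\cO^4\to\textstyle\bigwedge^2\cO^4\oplus\cO\to\cO^4\to\cO .
\end{equation*}
This complex is exact in degrees $0$ and $1$ by the acyclicity lemma. It is exact in degree $3$ because the syzygies of $d_1$ are the Koszul ones, and its cohomology in degree $4$ is $\cO_\Delta$. The remaining cohomology sheaf thus has projective dimension at most $2$. It is therefore reflexive, and equal to $\cO$. As $\Ext^3(\cO_\Delta,\cO)=0$, we get
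\begin{equation*}
\Theta'\Theta\cong\id\oplus\,\Pi,\qquad\Pi:=\cO_{X_0\times X_0}[2].
\end{equation*}

We identify functors with their kernels, which satisfy the Krull--Schmidt theorem. By adjunction, $\Theta$ is simple. It occurs exactly once in $\Theta\Theta'\Theta=\Theta\oplus\Theta\Pi$, because $\Theta\Pi(\cO_x)$ does not depend on $x$. Consider the unit followed by the counit,
\begin{equation*}
\id\longrightarrow\Theta\Theta'\longrightarrow\id .
\end{equation*}
After composition with $\Theta$, the first map is a split injection and the second is a split surjection. By multiplicity one, their composite is then invertible. The displayed composite is a scalar, so it is nonzero, and $\Theta\Theta'\cong\id\oplus\,Q$ for some $Q$. Squaring and cancelling gives
\begin{equation*}
Q\oplus Q^2\cong\Theta\Pi\Theta'=\Theta(\cO)^\vee\boxtimes\Theta(\cO)[2].
\end{equation*}

Now forget the equivariant structures, and transport these kernels from $S^4$ to $X_0^4$ by $\cE$ and $\cE^\vee$. The kernel $\Theta\Theta'$ becomes $G$, and the identity becomes $\cK_{13}\cK_{24}\oplus\cK_{14}\cK_{23}$. The kernel $Q$ becomes a summand of a shift of $(\cK\circ\cK)_{12}(\cK\circ\cK)_{34}$. By \eqref{even}, it is a sum of shifts of the simple object $\cK_{12}\cK_{34}$. The complex $G$ is invariant under permutations of the four factors, and the three products in \eqref{G} are pairwise non-isomorphic even up to shift. So exactly one copy of $\cK_{12}\cK_{34}$ occurs, with no shift. This proves \eqref{G}.

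The complex of morphisms between two different summands of \eqref{G} is an even shift of
\begin{equation*}
R\Gamma\bigl(X_0^2,(\cK\circ\cK)\otimes(\cK\circ\cK)\bigr).
\end{equation*}
Together with \eqref{even}, this shows that $\Ext^1(G,G)=0$.

\medskip
\emph{Step 3: deformation.}
Up to shift, $F$ is the kernel of the spherical twist along $\Psi$, which is an equivalence. So $\Ext^*(F,F)\cong HH^*(X_0)$, and $\Ext^2(F,F)$ has dimension $23$. The image of the semiregularity map contains the two-dimensional space $H^2(\cO_{X_0\times X_0})$. It also contains the contractions of $\mathfrak B$ with $H^1(T_{X_0})$ on the first factor, which form a space of dimension $21$ in $H^3(\Omega^1)$. The map is therefore injective. By (SR), $F$ extends to $\mathcal F$ on $\mathcal X\times_T\mathcal X$.

By \eqref{res}, $\mathcal Ext^2(\mathcal F,\cO)$ is locally the quotient of $\cO$ by four equations which define a subscheme smooth over $T$. It is thus flat over $T$, and $(\tau_{\le1}\mathcal F^\vee)[-1]$ is a deformation of $\cK$. We denote it again by $\cK$.

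The local form \eqref{local} persists. The zero scheme of $d_1$ is a deformation of the diagonal, so it is the diagonal because $H^0(T_{X_0})=0$. The syzygy $d_0$ is still the contraction of $d_1$ with a nondegenerate form. Hence, on a nearby fibre $X$, the complex $\cK[1]$ is a rank two bundle with $c_1=0$ off the diagonal.

Put $\kappa:=-\ch(\cK)$ on $X\times X$. By localization, $\kappa_3=0$, and $\kappa_4-\kappa_2^2/12=-c_4(-\cK)/6$ is a multiple of $\Delta_X$. The multiple is determined by the cohomology class on $X_0$. This proves \eqref{low}.

The isomorphisms ${}^t\cK\cong\cK$ and \eqref{G} extend to nearby fibres, because the relevant $\Ext^1$ groups vanish on the special fibre. The first shows that $\kappa$ is symmetric. The second gives \eqref{four}, by Grothendieck--Riemann--Roch.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hecke}]
\emph{Step 1: triangles on $S$.}
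Replacing $w$ by $(e-1)v-w$ if necessary, we choose phases with
\begin{equation*}
\varphi(v)<\varphi(v+w)<\varphi(w)<\varphi(v)+1 .
\end{equation*}
By \eqref{small}, semistable objects of class $w$ or $v+w$ are stable. So $M_0:=M_{\mathfrak s}(w)$ and $M_1:=M_{\mathfrak s}(v+w)$ are projective hyper-K\"ahler varieties of dimensions $2n$ and $2n+2e$, deformation equivalent to Hilbert schemes. They have ample classes $h_0$ and $h_1$ coming from $\Lambda\cap w^\perp$ and $\Lambda\cap(v+w)^\perp$ \cite{BM14a}.

Let $A\in X_0$ and $C\in M_0$, and let $A\to E\to C$ be a nonsplit extension. We claim that $E\in M_1$. The Harder--Narasimhan factors of $E$ have phases in $[\varphi(v),\varphi(w)]$. By \eqref{small}, their classes lie in $\mathbb Nv+\mathbb Nw$. If $E$ is not stable, it thus has a stable subobject of class $w$. This subobject maps isomorphically to $C$ and splits the extension, a contradiction.

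The same argument, for the basis $v+w,-v$, shows that the cone of a nonzero map $A\to E$ with $E\in M_1$ lies in $M_0$. Hence the space $Z_0$ of these triangles has two descriptions. It is $\mathbb P\Ext^1(C,A)$ over $X_0\times M_0$, and it is $\mathbb P\Hom(A,E)$ over $X_0\times M_1$.

Let $z$ be the tautological class for the first description. The class of $E$ in $K$-theory is the sum of those of $A$ and $C$, up to twists by line bundles on $Z_0$. This has two consequences. First, the Mukai symplectic forms satisfy $\sigma_1=\sigma_0+\sigma$ on $Z_0$. Second, $h_1$ is a nonzero multiple of $z$ modulo divisors from $X_0\times M_0$. So $Z_0\to X_0\times M_0\times M_1$ is finite with isotropic image, and $\dim Z_0\le2n+2+e$.

This bound is also the expected dimension. Porteous' formula therefore shows that, for $j\geq0$, the pushforward of $z^j[Z_0]$ to $X_0\times M_0$ is
\begin{equation}\label{port}
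c_{j+2-e}\bigl(\RHom(C,A)\bigr).
\end{equation}

\medskip
\emph{Step 2: positivity.}
By Mukai's isometries, the $H^{2,0}(X_0)\otimes H^{0,2}(M_0)$ component of $c_2(\RHom(C,A))$ is nonzero. Products of divisors have no such component. So \eqref{phi} and \eqref{port} give
\begin{equation*}
-\frac n2\int_{Z_0}(\sigma\bar\sigma)^2(\sigma_0\bar\sigma_0)^{n-1}h_1^e=\int_{Z_0}\sigma\bar\sigma^2\,\sigma_0^n\bar\sigma_0^{n-1}h_1^e\neq0 .
\end{equation*}
Every component of $Z_0$ contributes a nonnegative number to the left-hand integral. Hence (b) holds for any effective cycle supported on the whole of $Z_0$.

Let $Y$ be the image of a component of $Z_0$ in the triple product. It is Lagrangian. So when we forget one factor, the general fibre of $Y$ has dimension equal to the codimension of the image of $Y$ in that factor.

Suppose that $Y$ dominates $M_0$ and $M_1$, and that its image in $X_0$ has dimension at least $3$. Then $Y$ is generically finite over its images in $X_0\times M_0$ and $X_0\times M_1$, and its image in $M_0\times M_1$ has dimension at least $\dim Y-1$. A multidegree of an irreducible variety is positive if every partial sum of the exponents is at most the dimension of the corresponding projection \cite[Theorem A]{CCLMZ20}. So $Y$ satisfies the inequalities of (c) with $1\le i\le3$.

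Such a component exists. If $e=0$, take one that contributes positively to $\mu$; by \eqref{phi}, it dominates all three factors. If $e=1$, then by \eqref{port} the pushforward of $[Z_0]$ is an effective divisor on $X_0\times M_0$. Its restrictions to the two factors are nonzero, since up to sign they are the classes attached to $w\in v^\perp$ and $v\in w^\perp$. So some component is generically finite over a divisor that dominates $M_0$. This component dominates $M_1$ and is as required. The nonzero restriction to $M_0$ gives $\int h^4h_0^{2n-1}>0$. Thus (c) also holds for any effective cycle supported on the whole of $Z_0$.

\medskip
\emph{Step 3: deformation of $M_0$ and $M_1$.}
Let $C$ be a point of $M_i$. Then $\ch_1(\Psi C)$ is a nonzero multiple of $h$, and $\ch_2(\Psi C)\in\Q\fb$. The second assertion is linear in the Mukai vector. For $v$ it follows from the value of $[\kappa_2]$. For classes in $v^\perp$ it follows from the vanishing of the $H^2\otimes H^4$ component of $\kappa_3$. So both classes remain Hodge over $T$.

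By \eqref{add}, $\Ext^j(\Psi C,\Psi C')=\Ext^j(C,C')$ for $C,C'\in M_i$ and $j\le1$, and $\Ext^2(\Psi C,\Psi C)$ has dimension two. The image of the semiregularity map contains a vector $(\ast,\bar\sigma h)$. It also contains a nonzero vector $(\zeta\lrcorner h,0)$, for suitable $\zeta\in H^1(T_{X_0})$. So the map is injective.

It follows that $\Psi$ identifies $M_i$ with an open subset of the special fibre of the moduli space of complexes on $\mathcal X/T$, along which this space is smooth over $T$ by (SR). Distinct points of $M_i$ have disjoint neighbourhoods, because $\Hom(\Psi C,\Psi C')=0$ for $C\not\cong C'$. After shrinking $T$, we obtain a smooth proper family $\mathcal M_i\to T$ with special fibre $M_i$.

Let $\theta_i$ be $\ch_2$ of a twisted universal complex on a fibre of $\mathcal M_i\times_T\mathcal X$. On the special fibre, its $H^2\otimes H^2$ component identifies $h^\perp\subset H^2(X_0)$ with $h_i^\perp\subset H^2(M_i)$. This identification stays an isomorphism of Hodge structures over $T$. Hence $h_i$ stays a Hodge class, and is ample on nearby fibres. The very general fibre has Picard rank one.

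\medskip
\emph{Step 4: deformation of $Z_0$.}
For $x\in\mathcal X_b$, let $\cK_x$ be the restriction of $\cK$ to $\mathcal X_b\times\{x\}$. On the special fibre it is $\Psi(\cE_x)$. Let
\begin{equation*}
\mathcal Z\longrightarrow\mathcal X\times_T\mathcal M_1
\end{equation*}
be the proper morphism whose fibre over $(x,G)$ is $\mathbb P\Hom(\cK_x,G)$. By \eqref{add}, its special fibre over $T$ is $Z_0$.

Near a point $(A,E)$ of the special fibre, $\mathcal Z$ is cut out by $\dim\Ext^1(A,E)$ equations in a projective bundle with fibre $\mathbb P\Hom(A,E)$. Since $\Ext^2(A,E)=0$, every component has dimension at least
\begin{equation*}
\dim T+4+(2n+2e)-1-(v,v+w)=\dim T+2n+2+e .
\end{equation*}
By the bound on $\dim Z_0$, the morphism $\mathcal Z\to T$ is equidimensional near $0$. Its general fibre thus defines an effective cycle $Z$ of dimension $2n+2+e$, which specializes to a cycle supported on the whole of $Z_0$.

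Taking cones maps $\mathcal Z$ to the moduli space of complexes, and maps $Z_0$ into $M_0$. By properness, $\mathcal Z$ maps into $\mathcal M_0$ after shrinking $T$. We regard $Z$ as a cycle on the triple product.

Additivity of $\ch_2$ in the triangle $\cK_x\to G\to G'$ gives (a). By Mumford's theorem, (a) implies $\sigma_1=\sigma_0+\sigma$ on $Z$, for the forms induced by $\theta_i$ and $-\kappa_2$. The inequalities in (b) and (c) follow from Step 2 by continuity.
\end{proof}

\begin{example}
Theorem \ref{main} applies to varieties of lines on smooth cubic fourfolds, to smooth double EPW sextics, and to smooth Debarre--Voisin fourfolds. For a double EPW sextic, \eqref{abc} gives $o_X=h^4/12$, which is the class of a ramification point by \cite{Xu26}. So part (iii) recovers the vanishing proved there.
\end{example}

\section{Further applications}

In this section $X$ is any projective fourfold of $K3^{[2]}$-type, and $L$ is given by Theorem \ref{main}. Relation \eqref{abc} and its consequences hold on $X$, since they follow from \eqref{fujiki} and \eqref{sum}.

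We begin with the Fourier transform $\mathscr F:=(e^L)_*$ of \cite{SV16}.

\begin{corollary}
One has
\begin{equation*}
L^2=2\Delta_X-\frac2{25}(l_1+l_2)L-\frac1{575}\bigl(2l_1^2-23\,l_1l_2+2l_2^2\bigr).
\end{equation*}
Moreover,
\begin{equation*}
\CH^r_s(X)=\{\alpha\in\CH^r(X):\mathscr F(\alpha)\in\CH^{4-r+s}(X)\},
\end{equation*}
and $\CH^r_s(X)\cdot\CH^{r'}_{s'}(X)\subseteq\CH^{r+r'}_{s+s'}(X)$. Every point $x\in X$ satisfies
\begin{equation*}
x=o_X+\tfrac1{25}\,l\cdot L_*x+\tfrac12(L_*x)^2 .
\end{equation*}
\end{corollary}

\begin{proof}
The quadratic equation is \eqref{sum}, and the formula for $x$ is its restriction to $\{x\}\times X$. By \eqref{abc},
\begin{equation*}
L^3=\tfrac3{25}\,l_1l_2L,\qquad L^4=\tfrac3{575}\,l_1^2l_2^2 .
\end{equation*}
Hence \eqref{fujiki} shows that $L^j$ is an isomorphism from $\h^{8-2j}(X)$ to $\h^{2j}(X)$, and vanishes on the other summands. So $\mathscr F$ maps $\CH^r_s(X)$ isomorphically onto $\CH^{4-r+s}_s(X)$. This identifies the two gradings, and multiplicativity is Theorem \ref{main}(i).
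\end{proof}

As for any explicit multiplicative splitting, Beauville's weak splitting property is a formal consequence.

\begin{corollary}
The subring of $\CH^*(X)$ generated by divisors, $l$ and $c_4(X)$ injects into cohomology.
\end{corollary}

\begin{proof}
Divisors lie in $\CH^1(\h^2(X))$. In codimension two, $\Sym^2\operatorname{NS}(X)_\Q\oplus\Q\fb$ injects into $H^4(X)=\Sym^2H^2(X)$, since $\operatorname{NS}(X)_\Q\neq H^2(X)$. In codimension three, \eqref{abc} shows that the subring is $l\cdot\CH^1(X)$, and multiplication by $\fb$ is injective on $H^2(X)$. In codimension four, every product of divisors and $l$ is a multiple of $l^2$. So is $c_4(X)=\delta_2^*\Delta_X$, by \eqref{sum}.
\end{proof}

Finally, the whole motive is controlled by its summand of degree two.

\begin{corollary}
Let $X$ and $X'$ be projective fourfolds of $K3^{[2]}$-type. An isomorphism $\h^2(X)\cong\h^2(X')$ preserving $q$ extends uniquely to an isomorphism of algebras $\h(X)\cong\h(X')$, and this extension is compatible with integration. The motive $\h(X)$ is finite-dimensional in the sense of Kimura if and only if $\h^2(X)$ is.
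\end{corollary}

\begin{proof}
By \eqref{basis}, the motive is $\one\oplus V\oplus\Sym^2V\oplus V\oplus\one$ with $V=\h^2(X)$, and it is generated by $V$ as an algebra. By \eqref{fujiki}, its intersection pairing and triple products depend only on $(V,q)$. Both assertions follow.
\end{proof}

\end{document}
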